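# The exact tail of the stationary KPZ two-point function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balázs, Quastel and Seppäläinen proved that the two-point function $S(t,dx)$ of the stationary stochastic Burgers equation has $p$-th moment of order $t^{2p/3}$ for $1\le p<3$. We determine $S$ pointwise, up to a squared-logarithmic error in the exponent, for all $t\ge1$ and all $x$. Its decay is governed by an explicit rate function, which changes from cubic to quadratic at speed $3/2$. We also prove a local limit theorem. As a consequence, the KPZ scaling function satisfies $\log f_{\rm KPZ}(y)=-\frac8{27}|y|^3+O(\log^2|y|)$. This proves the asymptotics that Prähofer and Spohn proposed on numerical grounds and identifies their constant $0.295(5)$.

## 1. Introduction

Let $\xi$ be space-time white noise and $W$ an independent two-sided standard Brownian motion. Let
$$\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\qquad Z(0,x)=e^{W(x)},\qquad h=\log Z .$$
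Up to the sign of $h$, this is the case $\lambda=\nu=\frac12$, $\sigma=1$ of [BQS]. Other coefficients follow by scaling.

The two-point function is $S(t,dx)=E[\partial_xh(t,x)\,\partial_xh(0,0)]\,dx$, understood as a distribution. By [BQS] it is a symmetric probability measure, and
$$\operatorname{Var}h(t,x)=\int|y-x|\,S(t,dy)=|x|+2\int_{|x|}^\infty(y-|x|)\,S(t,dy).\tag{1}$$

### Previous results

The main theorem of [BQS] states that, for large $t$,
$$\operatorname{Var}h(t,0)\asymp t^{2/3},\qquad \int|x|^{p-2}\big[\operatorname{Var}h(t,x)-|x|\big]dx\asymp t^{2p/3}\quad(1<p<3).$$
Equivalently, $\int|x|^pS(t,dx)\asymp t^{2p/3}$ for $1\le p<3$. The best later results known to me are the following.

* **Polymer representation.** $S$ is the annealed law of a polymer endpoint. This was predicted by Maes and Thiery [MT] and proved by Gu and Komorowski [GK]; see also López and Pimentel [LP]. The paper [GK] also reproves the variance bound and gives the fixed-time bound $S(t,x)\le C_te^{-x^2/C_t}$.
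* **Weak convergence.** Borodin, Corwin, Ferrari and Vető [BCFV] proved that the rescaled height converges to the Baik–Rains law, following replica calculations of Imamura and Sasamoto [IS]. With the height tails of Corwin and Ghosal [CG], this gives convergence of the variance. Hence the rescaled $S$ converges *weakly* to the scaling function $f_{\rm KPZ}$. Weak convergence for TASEP and ASEP is in [BFP] and [LS2].
* **Tails in related models.** Bounds of the form $e^{-c|x|^3/t^2}$, without the sharp constant, hold for exit points in stationary last passage percolation [EJS, Bh] and stationary polymers [LS1], and for the second class particle in ASEP [LS2].
* **A numerical prediction.** Prähofer and Spohn [PS, (5.19)] estimated that $\log f_{\rm KPZ}(y)=-c|y|^3+o(|y|)$ with $c=0.295(5)$. I know of no earlier proof of this, or determination of $c$.

### New results

Define
$$I(v)=\begin{cases}\frac4{27}|v|^3,&|v|\le\frac32,\\[3pt] \frac12\big(|v|-\frac12\big)^2,&|v|\ge\frac32.\end{cases}$$
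This function is convex and $C^1$. Its second derivative jumps at $|v|=3/2$. Throughout, $c$ and $C$ denote positive universal constants.

**Theorem 1.**

(a) For all $t>0$ and $x\ge0$,
$$S(t,(x,\infty))\le e^{-tI(x/t)}.$$

(b) For $t\ge1$, $S(t,dx)$ has a smooth density $S(t,x)$. For all $x\in\mathbb R$, with $u=|x|/t^{2/3}$,
$$e^{-C\log^2(2+u)}\ \le\ t^{2/3}\,S(t,x)\,e^{tI(x/t)}\ \le\ C(1+u)^2 .$$

(c) For the same $t$, $x$ and $u$,
$$e^{-C\log^2(2+u)}\ \le\ t^{-2/3}\big[\operatorname{Var}h(t,x)-|x|\big]\,e^{tI(x/t)}\ \le\ C .$$

Taking $x=0$ in (c) recovers the variance bound of [BQS]. Integrating (b) and (c) recovers their moment bounds and removes the restriction $p<3$. Part (b) also gives the exact exponential rate in every regime $|x|\gg t^{2/3}$. In particular,
$$t^{-1}\log S(t,vt)\to-I(v)\qquad\text{for every }v\in\mathbb R.$$

Let $g_{\rm BR}(y)$ be the variance of the Baik–Rains law $F_y$, and put $f_{\rm KPZ}=g_{\rm BR}''/4$, as in [PS].

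**Theorem 2.** For $t\ge1$ let $f_t(y)=(2t^2)^{1/3}S\big(t,(2t^2)^{1/3}y\big)$.

(a) Each $f_t$ extends to an entire function, and $f_t\to f_{\rm KPZ}$ locally uniformly on $\mathbb C$ as $t\to\infty$.

(b) For all real $y$,
$$e^{-C\log^2(2+|y|)}\ \le\ f_{\rm KPZ}(y)\,e^{\frac8{27}|y|^3}\ \le\ C(1+|y|)^2 .$$

(c) For every $p>0$,
$$t^{-2p/3}\int|x|^pS(t,dx)\to2^{p/3}\int|y|^pf_{\rm KPZ}(y)\,dy .$$

Part (b) proves the Prähofer–Spohn asymptotics, including the error term, with $c=8/27=0.2962\ldots$

The cubic exponent and the finiteness of higher scaled moments are expected from the works above. The main new points are the exact rate function, the matching pointwise lower bound, and the local limit theorem. I do not determine the exact prefactor in Theorem 1(b).

### Method and credit

The key input is an exact formula, (5) below, for a fractional moment of a quenched polymer probability. It combines two known ideas:

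* the moment generating function identity of Rains [R] and Emrah, Janjigian and Seppäläinen [EJS], extended to polymers in [LS1];
* the invariance of partition functions under the geometric Pitman transform, which goes back to Noumi and Yamada [NY] (see [DOV] for zero temperature).

Formula (5) gives Theorem 1(a) in a few lines. For the lower bound, we show that the fractional moment bound is almost attained. We then use Cameron–Martin shifts to pass to probabilities and densities.

The form of $I$ was suggested by the upper-tail variational picture of [DDV], which is not used in the proofs.

## 2. Notation and quoted facts

Fix $t>0$. Let $\mathcal Z(t,x\,|\,0,y)$ be the Green's function of the stochastic heat equation, and put
$$K(y)=e^{t/24}\mathcal Z(t,0\,|\,0,y).$$
For $\theta,y\in\mathbb R$ define
$$R_\theta(y)=\int_y^\infty K(z)e^{W(z)-W(y)+\theta(z-y)}dz,\qquad L_\theta(y)=\int_{-\infty}^yK(z)e^{W(z)-W(y)+\theta(z-y)}dz .$$
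Write $R_\theta=R_\theta(0)$ and $L_\theta=L_\theta(0)$. Let $Q^\theta$ be the random probability measure with density proportional to $K(y)e^{W(y)+\theta y}$.

Besides (1), we use the following known facts.

**(F1)** [ACQ, GK, LP] The process $K$ is positive and continuous, with mean $e^{t/24}(2\pi t)^{-1/2}e^{-y^2/2t}$. It has the same law as $K(-\,\cdot)$ and as $e^{t/24}\mathcal Z(t,\cdot\,|\,0,0)$. The process $K(y)e^{y^2/2t}$ is stationary. Moreover $S(t,\cdot)=E\,Q^0(\cdot)$, and $h(t,\cdot)-h(t,0)$ is a two-sided Brownian motion.

**(F2) Burke property** [OY, Theorem 5, with Dufresne's identity]. Let $H$ and $B$ be independent two-sided Brownian motions with drifts $\alpha>0$ and $0$. Set
$$r(x)=\log\int_{-\infty}^xe^{H(y)-H(x)+B(x)-B(y)}dy .$$
Then $H+r$ and $B-r$ have the increments of independent Brownian motions with drifts $\alpha$ and $0$. For each $x$, their increments on $(-\infty,x]$ are independent of $r(x)$, and $e^{-r(x)}$ has the Gamma$(\alpha)$ law.

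**(F3) Intermediate disorder limit** [Ni, Corollary 1.7, after reflection]. For independent two-sided Brownian motions $B_1,\dots,B_m$ let
$$Z_m(y,x)=\int_{y=s_0<s_1<\dots<s_m=x}\exp\Big(\sum_{k=1}^m\big[B_k(s_k)-B_k(s_{k-1})\big]\Big)\,ds_1\cdots ds_{m-1}.$$
Put
$$\kappa=\sqrt{m/t},\qquad T=\sqrt{mt},\qquad \mu=\kappa+\tfrac12,\qquad c_m=\kappa^me^{-\mu T+t/24}.$$
Then $K_m(y)=c_me^{\mu y}Z_m(y,T)1_{y<T}$ converges to $K$ in finite-dimensional distributions.

**(F4)** [BCFV] For each $y$, the variable $(t/2)^{-1/3}\big[h(t,(2t^2)^{1/3}y)+t/24\big]$ converges in law to $F_y$. This is used only to identify the limit in Theorem 2.

We also need three elementary tools.

**Shear invariance.** By (F1), $L_{-\theta}\overset d=R_\theta$, and
$$\big(L_\theta(y),R_\theta(y)\big)\overset d=e^{-y^2/2t}\big(L_{\theta-y/t},R_{\theta-y/t}\big),\qquad Q^\theta(y+\cdot)\overset d=Q^{\theta-y/t}.\tag{2}$$

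**Association.** A random vector is *associated* if any two bounded nondecreasing functions of it have nonnegative covariance. Independent variables are associated. The property is preserved by nondecreasing maps, independent unions and limits in law [EPW].

Approximating the $B_k$ by linear interpolation shows that the finite-dimensional marginals of $K_m$ are associated. By (F3), so are those of $K$. Those of $W$ are associated too. Riemann sums now give:

* conditionally on $W$, any finite family of the variables $L_\theta(y),R_\theta(y)$ is associated;
* unconditionally, each pair $(L_\alpha,R_\beta)$ is associated.

**A Cameron–Martin inequality.** If $F\ge0$, $\psi(0)=0$ and $\psi'\in L^2(\mathbb R)$, then
$$\big(EF(K,W)\big)^2\le e^{\|\psi'\|_2^2}\;EF(K,W+\psi)\;EF(K,W-\psi).\tag{3}$$
This follows from Cauchy–Schwarz, since $EF(K,W\pm\psi)=E\big[F(K,W)e^{\pm\int\psi'dW-\|\psi'\|_2^2/2}\big]$.

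## 3. Three moment relations

**Proposition 3.** For all real $\alpha,\beta$,
$$E(L_\alpha+R_\beta)^{\alpha-\beta}\le e^{t(\alpha^3-\beta^3)/6},\quad\text{with equality if }0\le\alpha-\beta\le1.\tag{4}$$
If $n=\beta-\alpha\in(0,1]$, then
$$E\Big(\frac{R_\beta}{L_\alpha+R_\beta}\Big)^n=e^{t(\alpha^3-\beta^3)/6}\,ER_\alpha^n .\tag{5}$$
If $0<\varepsilon\le n\le1$ and $y\ge0$, then
$$E\big[R_{-n/2}(0)^{n-\varepsilon}R_{-n/2}(-y)^\varepsilon\big]\le\exp\Big(\frac{tn^3}{24}-\frac{\varepsilon ny}2+\frac{\varepsilon^2y}2\Big).\tag{6}$$

*Proof.* We prove versions of these relations for the model in (F3), and then let $m\to\infty$.

**Step 1: a change of measure.** For $a,b>0$, let $E^{a,b}$ denote expectation when
$$H_0(y)=W(y)+ay1_{y<0}+by1_{y>0}.$$
Define recursively
$$e^{H_k(x)}=\int_{-\infty}^xe^{H_{k-1}(y)+B_k(x)-B_k(y)}dy,\qquad r_k=H_k-H_{k-1},\qquad\tilde B_k=B_k-r_k .$$
Thus $e^{H_m(x)}=\int_{-\infty}^xe^{H_0(y)}Z_m(y,x)\,dy$.

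Fix $T'\ge T$. When $a=b$, induction using (F2) shows that the following objects are mutually independent:

* the variables $e^{-r_1(T')},\dots,e^{-r_m(T')}$, each with the Gamma$(a)$ law;
* the increments on $(-\infty,T']$ of $\tilde B_1,\dots,\tilde B_m,H_m$, which are Brownian with drifts $0,\dots,0,a$.

Let $F\ge0$ be a functional of these increments. We claim that
$$E^{a,b}\big[e^{(a-b)H_m(T)}F\big]=\Phi_m(a,b)\,\tilde EF,\qquad\Phi_m(a,b)=\Big(\frac{\Gamma(b)}{\Gamma(a)}\Big)^me^{(a^2-b^2)T/2}.\tag{7}$$
Under $\tilde E$, the $\tilde B_k$ are independent standard Brownian motions. The process $H_m$ is an independent Brownian motion with drift $a$ to the left of $T$ and drift $b$ to the right of $T$.

To prove (7), note that on $(-\infty,T']$ the $(a,b)$ model has density
$$\exp\big((b-a)H_0(T')-(b^2-a^2)T'/2\big)$$
with respect to the $(a,a)$ model. Since $H_0=H_m-\sum_kr_k$, the product of this density with $e^{(a-b)H_m(T)}$ is
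$$e^{(a^2-b^2)T/2}\cdot\prod_{k=1}^me^{-(b-a)r_k(T')}\cdot e^{(b-a)(H_m(T')-H_m(T))-(b^2-a^2)(T'-T)/2}.$$
The middle factor is independent of $F$ and of the last factor, and has mean $(\Gamma(b)/\Gamma(a))^m$. The last factor changes the drift of $H_m$ on $[T,T']$ from $a$ to $b$. This proves (7).

**Step 2: a pathwise identity.** Define $\tilde Z_m$ like $Z_m$, but from the $\tilde B_k$. We claim that for $y<T$,
$$A(y):=\int_y^Te^{H_0(z)-H_0(y)}Z_m(z,T)\,dz=\int_y^T\tilde Z_m(y,z)\,e^{H_m(T)-H_m(z)}dz.\tag{8}$$

Put $V=e^{H_k-B_k}$. Then $V'=e^{H_{k-1}-B_k}$ and $V'/V^2=e^{\tilde B_k-H_k}$. Integrating, for all $y<x$,
$$\begin{aligned}\int_y^xe^{H_{k-1}(z)-H_{k-1}(y)+B_k(x)-B_k(z)}dz&=e^{B_k(x)-H_{k-1}(y)}\big(V(x)-V(y)\big)\\&=\int_y^xe^{\tilde B_k(z)-\tilde B_k(y)+H_k(x)-H_k(z)}dz .\end{aligned}$$
So the pairs $(H_{k-1},B_k)$ and $(\tilde B_k,H_k)$ have the same two-line partition functions.

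The left side of (8) is the partition function from $y$ to $T$ across the lines $(H_0,B_1,\dots,B_m)$. Replacing adjacent pairs successively turns these lines into $(\tilde B_1,\dots,\tilde B_m,H_m)$. This proves (8).

**Step 3: consequences.** By (8), $A(0)$ depends only on the increments of the $\tilde B_k$ and $H_m$ to the left of $T$. These have the same law under $\tilde E$ as under $E^{a,a}$. Hence (7) gives
$$E^{a,a+n}\big[e^{-nH_m(T)}A(0)^n\big]=\Phi_m(a,a+n)\,E^{a,a}A(0)^n.\tag{9}$$

Next, on the right side of (8), reflect $z\mapsto T-z$ and reverse the order of the lines. This shows that under $E^{b,b}$ the process $A(y)$ has the law of
$$y\mapsto\int_0^{T-y}e^{W(z)+bz}Z_m(z,T-y)\,dz.$$
In the $(b+n,b)$ model, this integral is at most $e^{H_m(T-y)}$. So for $y\ge0$, (7) gives
$$\begin{aligned}E^{b,b}\big[A(0)^{n-\varepsilon}A(-y)^\varepsilon\big]&\le E^{b+n,b}\big[e^{nH_m(T)}e^{\varepsilon(H_m(T+y)-H_m(T))}\big]\\&=\Phi_m(b+n,b)\,e^{\varepsilon by+\varepsilon^2y/2}.\end{aligned}\tag{10}$$

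**Step 4: scaling.** Define $L^m_\theta(y)$ and $R^m_\theta(y)$ using $K_m$ in place of $K$. With $(a,b)=(\mu+\alpha,\mu+\beta)$ we have
$$L^m_\alpha+R^m_\beta=c_me^{H_m(T)},\qquad R^m_\beta=c_mA(0).$$
With $a=b=\mu+\theta$ we have $R^m_\theta(y)=c_me^{\mu y}A(y)$.

Therefore (7) with $F=1$, (9), and (10) with $b=\mu-n/2$ give the analogues of (4), (5) and (6) for $L^m,R^m$. The analogue of (4) is an equality. In these analogues, $e^{t(\alpha^3-\beta^3)/6}$ is replaced by
$$c_m^{\alpha-\beta}\Phi_m(\mu+\alpha,\mu+\beta)=\exp\int_\alpha^\beta\big[m\Psi(\mu+z)-(\mu+z)T-\log c_m\big]dz,$$
where $\Psi=\Gamma'/\Gamma$. In (6), this replacement is made for $e^{tn^3/24}$, with $\alpha=-\beta=n/2$.

We have $\Psi(w+\frac12)=\log w+\frac1{24w^2}+O(w^{-4})$. Also $m/\kappa=T$, $m/\kappa^2=t$ and $m/\kappa^3\to0$. So the integrand tends to $-tz^2/2$ locally uniformly, and the displayed factor tends to $e^{t(\alpha^3-\beta^3)/6}$.

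**Step 5: the limit.** We use a standard fact (cf. [CK]). Suppose that nonnegative processes $X_m$ converge to $X$ in finite-dimensional distributions, and that $\int EX_m\to\int EX<\infty$. Then $\int X_m\to\int X$ in law, and the integrals are uniformly integrable. The same holds jointly for finitely many processes.

To see this, replace $X_m$ by $\min(X_m,D)1_{[-D,D]}$. The resulting $L^1$ error converges to the corresponding error for $X$, which is small for large $D$. The truncated integral is within $2D^2/\sqrt k$ in $L^2$ of its Monte Carlo approximation by $k$ independent uniform points. That approximation converges in law. Finally, nonnegative variables that converge in law, and whose means converge to the mean of the limit, are uniformly integrable.

Now $e^{-t/24}EK_m$ is the density of $T-\mathrm{Gamma}(m)/\kappa$. This variable converges to $N(0,t)$ together with all its exponential moments. By (F3), the variables $L^m_\theta(y),R^m_\theta(y)$ therefore converge jointly in law and are uniformly integrable.

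Fatou's lemma gives the inequalities in (4) and (6). Uniform integrability gives the equality in (4) and convergence of the right side of (5). The variable on the left side of (5) is bounded by one, so its expectation also converges. ∎

## 4. The upper bound

For $0<n\le1$ put
$$M_n(x)=E\big[Q^0((x,\infty))^n\big],\qquad G(x)=M_1(x)=S(t,(x,\infty)),$$
and
$$\varphi_n(v)=\frac n2\Big(v-\frac n2\Big)^2=\frac{v^3-(v-n)^3}6-\frac{n^3}{24}.$$
Identity (5) with $\alpha=-v$ reads
$$E\Big(\frac{R_{n-v}}{L_{-v}+R_{n-v}}\Big)^n=e^{-t\varphi_n(v)}\;e^{-tn^3/24}ER_{-v}^n .\tag{11}$$

By (2), $M_n(vt)=E\big(R_{-v}/(L_{-v}+R_{-v})\big)^n$. This is at most the left side of (11), because $R_\theta$ increases with $\theta$. If $v\ge n/2$, then (4) gives
$$ER_{-v}^n\le E(L_{n/2}+R_{-n/2})^n=e^{tn^3/24}.$$
Therefore
$$G(vt)\le M_n(vt)\le e^{-t\varphi_n(v)}\qquad(0<n\le1,\ v\ge n/2).\tag{12}$$

Since
$$\partial_n\varphi_n(v)=\tfrac12\big(v-\tfrac n2\big)\big(v-\tfrac{3n}2\big),\tag{13}$$
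the function $n\mapsto\varphi_n(v)$ increases up to $n=\min(2v/3,1)$, where it equals $I(v)$. **This proves Theorem 1(a).**

## 5. A two-point estimate

In this section $0<n\le1$ and $n^3t\ge1$.

**Lemma 4.** Let $5n/4\le a\le2n$ and $\Phi=e^{-t(a^3-(a-n)^3)/6}$. Then $EL_{-a}^{-n}\le Cn^3t\,\Phi$.

*Proof.* Put $b=a-n\ge n/4$ and $z_0=(2e^{tb^3/3})^{1/(2b)}\ge1$. By (4), $ER_{-b}^{2b}\le e^{tb^3/3}$. Hence $P(R_{-b}\le z_0)\ge\frac12$.

For $z\ge z_0$, association and (4) give
$$\tfrac12P(L_{-a}\le z)\le P(L_{-a}+R_{-b}\le2z)\le(2z)^n\Phi .$$
Similarly, for every $z>0$,
$$P(L_{-a}\le z)^2\le P(L_{-a}+R_a\le2z)\le(2z)^{2a}e^{-ta^3/3}.$$

Insert these bounds into $EL_{-a}^{-n}=\int_0^\infty nz^{-n-1}P(L_{-a}\le z)\,dz$. The range $z<z_0$ contributes at most
$$\frac nb\,2^az_0^be^{-ta^3/6}\le C\Phi.$$
The rest contributes at most
$$\int_1^\infty nz^{-n-1}\min(1,4z^n\Phi)\,dz\le4\Phi\big(1+\log\Phi^{-1}\big)\le Cn^3t\,\Phi .\qquad∎$$

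**Lemma 5.** Let $v=\frac{3n}2+\delta$ with $0\le\delta\le\frac n2$. Let $0\le y\le nt/4$ and $0<\varepsilon\le n$. Then
$$E\big[Q^{-v}((0,\infty))^{n-\varepsilon}\,Q^{-v}((-y,\infty))^\varepsilon\big]\le Cn^3t\;e^{-t\varphi_n(v)+(\varepsilon\delta+\varepsilon^2)y}.$$

*Proof.* The normalizing constant of $Q^{-v}$ is at least $e^{W(-y)+vy}L_{-v}(-y)$. So the variable in the expectation is at most
$$e^{-(n-\varepsilon)(W(-y)+vy)}\;R_{-v}(0)^{n-\varepsilon}R_{-v}(-y)^\varepsilon\;L_{-v}(-y)^{-n}.$$

Given $W$, the product of the $R$ factors increases with $K$, while the $L$ factor decreases. By association, the conditional expectation of their product is at most the product of their conditional expectations.

The conditional expectation of the $L$ factor depends only on the increments of $W$ to the left of $-y$. Everything else depends only on the increments to the right of $-y$. So the expectation is at most
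$$e^{-(n-\varepsilon)vy}\;E\big[e^{-(n-\varepsilon)W(-y)}R_{-v}(0)^{n-\varepsilon}R_{-v}(-y)^\varepsilon\big]\;EL_{-v}(-y)^{-n}.\tag{14}$$

In the first expectation, the Cameron–Martin formula produces the factor $e^{(n-\varepsilon)^2y/2}$ and adds drift $n-\varepsilon$ to $W$ on $[-y,0]$. The total drift remains at most $-n/2$. By monotonicity and (6), this expectation is at most
$$\exp\Big(\frac{(n-\varepsilon)^2y}2+\frac{tn^3}{24}-\frac{\varepsilon ny}2+\frac{\varepsilon^2y}2\Big).$$

For the second expectation, apply (2) and Lemma 4 with $a=v-y/t$:
$$EL_{-v}(-y)^{-n}=e^{ny^2/2t}EL_{-a}^{-n}\le Cn^3t\,\exp\Big(-t\,\frac{v^3-(v-n)^3}6+nvy-\frac{n^2y}2\Big).$$

After substitution in (14), the coefficient of $y$ in the exponent is $\varepsilon(v-\frac{3n}2)+\varepsilon^2$. The remaining terms sum to $-t\varphi_n(v)$. ∎

## 6. The upper bound is almost attained near every point

**Proposition 6.** There is a universal $N_0$ with the following property. If $t\ge1$, $x>0$ and $N:=tI(x/t)\ge N_0$, then some $x'>0$ satisfies
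$$\frac{x(x'-x)^2}{t^2}\le C\log^2N,\qquad G(x')\ge e^{-tI(x'/t)-C\log^2N}.$$

*Proof.* Set
$$v=x/t,\qquad n=\min(2v/3,1),\qquad\ell=n^{-2},\qquad\tau=n^3t,\qquad\lambda=\log N .$$
Then $N=t\varphi_n(v)$. Also $\tau\le2N$, with equality when $v\le3/2$.

**Step 1: a moment lower bound.** We show that
$$e^{-tn^3/24}ER_{-v}^n\ge cN^{-1/2}.\tag{15}$$

If $n=1$, the left side equals $(2\pi)^{-1/2}\int_0^\infty e^{-z^2/2-\sqrt{2N}z}dz$, and (15) follows.

If $n<1$, then $v-n/2=n$. Splitting $[0,\infty)$ into intervals of length $\ell$ gives
$$R_{-n/2}\le\sum_{j\ge0}e^{n\ell}\,e^{W(j\ell)-nj\ell/2}\,R_{-v}(j\ell).$$
Here $W(j\ell)$ is independent of $R_{-v}(j\ell)$. By (2), $ER_{-v}(j\ell)^n\le e^{-j^2/2\tau}ER_{-v}^n$.

Use the equality in (4), symmetry, and subadditivity of $z\mapsto z^n$. They give
$$\tfrac12e^{tn^3/24}\le ER_{-n/2}^n\le e\sum_{j\ge0}e^{-j^2/2\tau}\,ER_{-v}^n\le C\sqrt N\,ER_{-v}^n .$$
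This proves (15).

**Step 2: a point where $M_n$ is large.** We have
$$\frac{R_{n-v}}{L_{-v}+R_{n-v}}\le\int_0^\infty e^{ny}Q^{-v}(dy)\le\sum_{j\ge0}e^{n(j+1)\ell}Q^{-v}((j\ell,\infty)).$$
Take $n$-th moments and use (2), (11) and (15):
$$\sum_{j\ge0}e^jM_n(x+j\ell)\ge cN^{-1/2}e^{-N}.$$

Write $M_n(x+j\ell)=a_je^{-t\varphi_n(v+j\ell/t)}$. By (12), $0\le a_j\le1$. Since
$$t\varphi_n(v+j\ell/t)=N+\Big(\frac vn-\frac12\Big)j+\frac{j^2}{2\tau},$$
we obtain
$$\sum_{j\ge0}a_j\,e^{-(v/n-3/2)j-j^2/2\tau}\ge cN^{-1/2}.$$

The weights multiplying the $a_j$ sum to at most $C\sqrt N$. Let $j_*=2\sqrt{\tau\lambda}$ if $v\le3$, and $j_*=4\lambda/v$ if $v>3$. In both cases the weights with $j>j_*$ sum to at most $CN^{-3/2}$. Hence $a_j\ge c/N$ for some $j\le j_*$.

For this $j$ put
$$x_1=x+j\ell,\qquad v_1=x_1/t,\qquad \mathcal E=e^{-t\varphi_n(v_1)}.$$
Then
$$\frac{x(x_1-x)^2}{t^2}\le C\lambda^2,\qquad\frac cN\,\mathcal E\le M_n(x_1)\le\mathcal E,\qquad\mathcal E\ge e^{-tI(v_1)}.\tag{16}$$

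If $n=1$, then $M_n=G$, and we are done with $x'=x_1$.

From now on assume $n<1$. Then $\tau=2N$, and $v_1=\frac{3n}2+\delta$ with
$$0\le\delta\le n\sqrt{2\lambda/N}\le n/2.$$

**Step 3: an event on which the mass to the left is controlled.** Write $Q=Q^{-v_1}$ and $q_k=Q((-k\ell,\infty))$. Thus $Eq_0^n=M_n(x_1)$. For $k\ge1$ set
$$\varepsilon_k=n\sqrt{\frac\lambda{k+\lambda}},\qquad b_k=\frac{12\lambda}{\varepsilon_k}=\frac{12}n\sqrt{\lambda(k+\lambda)}.$$
Let $k_*=\lfloor N/2\rfloor$.

For $1\le k\le k_*$ we have $k\ell\le nt/4$ and $(\varepsilon_k\delta+\varepsilon_k^2)k\ell\le2\lambda$. So Lemma 5 gives
$$E\big[q_0^n;\ q_k>e^{b_k}q_0\big]\le N^{-12}E\big[q_0^{n-\varepsilon_k}q_k^{\varepsilon_k}\big]\le CN^{-9}\mathcal E .$$

Next let $\varepsilon=\varepsilon_{k_*}$, which is at most $n\sqrt{2\lambda/N}$. By (13),
$$t\big[\varphi_n(v_1)-\varphi_{n-\varepsilon}(v_1)\big]\le tn\varepsilon\big(\delta+\tfrac32\varepsilon\big)\le10\lambda .$$
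So (12) gives
$$E\big[q_0^n;\ q_0<e^{-b_{k_*}}\big]\le N^{-12}Eq_0^{n-\varepsilon}\le N^{-2}\mathcal E .$$

By (16), for large $N$ these exceptional events together carry at most half of $Eq_0^n$. Outside them, $-\log q_0$ lies in $[0,b_{k_*}]$. Divide this interval into at most $N$ pieces of length at most $1/n$.

By the pigeonhole principle, there is $s\in[0,b_{k_*}]$ such that the event
$$\mathcal A=\big\{e^{-s}\le q_0\le e^{-s+1/n},\ \ q_k\le e^{b_k}q_0\text{ for }1\le k\le k_*\big\}$$
satisfies $E[q_0^n;\mathcal A]\ge cN^{-2}\mathcal E$. Hence
$$P(\mathcal A)\ge cN^{-2}e^{ns}\mathcal E.\tag{17}$$
On $\mathcal A$ we also have $q_k\le1\le e^sq_0$. Therefore $q_k\le e^{\min(b_k,s)}q_0$ for every $k\ge1$.

**Step 4: shifting the initial data.** Let $\psi=0$ on $[0,\infty)$, let
$$\psi(-k\ell)=\min(b_{k+1},s)+\lambda\qquad(k\ge1),$$
and interpolate linearly. Then $\psi$ is nonincreasing, and it equals $s+\lambda$ on $(-\infty,-k_*\ell]$. Since $n(b_{k+1}-b_k)\le6\sqrt{\lambda/k}$,
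$$\|\psi'\|_2^2\le n^2(b_2+\lambda)^2+\sum_{k=2}^{k_*}\frac{36\lambda}k\le C\lambda^2 .$$

On $\mathcal A$,
$$\int_{-\infty}^{-\ell}e^{-\psi}dQ\le\sum_{k=1}^{k_*-1}e^{-\psi(-k\ell)}q_{k+1}+e^{-s-\lambda}\le\frac{k_*}N\,q_0\le\int_0^\infty e^{-\psi}dQ .$$
So on $\mathcal A$, replacing $W$ by $W-\psi$ produces a polymer measure that gives mass at least $\frac12$ to $(-\ell,\infty)$. It follows that
$$P\big((K,W+\psi)\in\mathcal A\big)\le P(q_1\ge\tfrac12)\le2G(x_1-\ell).$$

Adding $\psi$ to $W$ multiplies $q_0$ by at least $e^{-s-\lambda}$. So by Markov's inequality and (16),
$$P\big((K,W-\psi)\in\mathcal A\big)\le P(q_0\ge e^{-2s-\lambda})\le Ne^{2ns}\mathcal E .$$

Apply (3) to $F=1_{\mathcal A}$, and insert these two bounds and (17). The factors $e^{2ns}$ cancel, leaving
$$G(x_1-\ell)\ge e^{-C\lambda^2}\mathcal E\ge e^{-tI(v_1)-C\lambda^2}.$$

Take $x'=x_1-\ell$. It is positive because $x=3N\ell$. We have $x\ell^2/t^2=3/(4N)$ and
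$$tI(v_1)-tI(x'/t)\le\ell I'(v_1)\le\tfrac49\ell v_1^2\le2.$$
Together with (16), this shows that $x'$ has both required properties. ∎

## 7. From tails to densities

Let $t\ge1$, and set
$$\sigma=t^{2/3},\qquad g(u)=G(\sigma u),\qquad J(u)=tI(ut^{-1/3}).$$
Theorem 1(a) says that $g(u)\le e^{-J(u)}$ for $u\ge0$.

The function $J$ is even and convex, and $J(u)/u^2$ is nondecreasing on $(0,\infty)$. It equals $\frac4{27}|u|^3$ on $[-1,1]$. For $u\ge1$,
$$\tfrac4{27}u^2\le J(u)\le\tfrac4{27}u^3,\qquad\tfrac49u\le J'(u)\le\tfrac49u^2.\tag{18}$$

**Lemma 7.** The function $g$ extends to an entire function. This extension is bounded on each horizontal strip, uniformly in $t\ge1$.

Let $\rho=-g'$, so that $\rho(u)=\sigma S(t,\sigma u)$. For real $u,w$ and $\Lambda>|w|$,
$$\rho(u)\le\eta+e^{\Lambda w^2}\sqrt{\big(\rho(u-w)+\eta\big)\big(\rho(u+w)+\eta\big)},\qquad\eta=Ce^{-J(\Lambda-|w|)/2}.\tag{19}$$

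*Proof.* Write $\theta=wt^{-1/3}$. Let $Q^\theta_\Lambda$ be $Q^\theta$ conditioned on $[-\sigma\Lambda,\sigma\Lambda]$. For a Borel set $U$ put
$$\Gamma_\Lambda(w)=EQ^\theta_\Lambda(\sigma U).$$
For any $\Lambda'\ge\Lambda$, the Cameron–Martin formula gives
$$\Gamma_\Lambda(w)=E\big[Q^0_\Lambda(\sigma U)\,e^{wY-\Lambda'w^2}\big],\qquad Y=t^{-1/3}\big(W(\sigma\Lambda')-W(-\sigma\Lambda')\big).\tag{20}$$
Hence $\Gamma_\Lambda$ is entire in $w$. The modulus of the exponential in (20) is $e^{\Lambda'(\operatorname{Im}w)^2}$ times its value at $\operatorname{Re}w$. In particular $|\Gamma_\Lambda(w)|\le e^{\Lambda|w|^2}$.

For real $w$, (2) gives $EQ^\theta(\sigma U)=S(t,\sigma(U-w))$. If also $|w|<\Lambda$, Theorem 1(a) gives
$$E\big|Q^\theta_\Lambda(\sigma U)-Q^\theta(\sigma U)\big|\le EQ^\theta(\{|y|>\sigma\Lambda\})\le2e^{-J(\Lambda-|w|)}.\tag{21}$$

Now use (20) with $\Lambda'=2\Lambda$, and apply (21) at $\operatorname{Re}w$. For complex $w$ with $|w|<\Lambda$, this yields
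$$|\Gamma_{2\Lambda}(w)-\Gamma_\Lambda(w)|\le4e^{2\Lambda|w|^2-J(\Lambda-|w|)}.$$
By (18), the sequence $\Gamma_{2^k}$ converges locally uniformly on $\mathbb C$, with bounds independent of $t$ and $U$. For $U=(u,\infty)$, its limit equals $g(u-w)$ at real $w$. Since $u$ is arbitrary, this proves the first assertion. Cauchy's estimates then give $|\rho|+|\rho'|\le C$ on $\mathbb R$.

For (19), take $U=(u,u+d)$ with $d=e^{-J(\Lambda-|w|)/2}$. By (21) and the bound on $\rho'$,
$$\Gamma_\Lambda(w')=d\,\rho(u-w')+O(d^2)\qquad\text{for }w'\in\{0,w,-w\}.$$
By (20) and Cauchy–Schwarz, $\Gamma_\Lambda(0)^2\le e^{2\Lambda w^2}\Gamma_\Lambda(w)\Gamma_\Lambda(-w)$. Taking square roots and dividing by $d$ gives (19). ∎

### Proof of Theorem 1(b)

By symmetry, take $u\ge0$.

**Upper bound.** Since $\rho\le C$, we may assume $u\ge2$. Apply (19) with $\Lambda=3u$ and $0\le w\le u^{-2}$. Then $\Lambda w^2\le1$ and $\eta\le Ce^{-J(2u)/2}\le Ce^{-2J(u)}$. So
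$$\rho(u)\le Ce^{-2J(u)}+C\big(\rho(u-w)+\rho(u+w)\big).$$
Average over $w\in[0,u^{-2}]$, and use Theorem 1(a) and (18):
$$\rho(u)\le Ce^{-2J(u)}+Cu^2g(u-u^{-2})\le Cu^2e^{-J(u)}.\tag{22}$$

**Lower bound for $u\ge u_0$.** Here $u_0$ is a large universal constant. By (18), $\log J(u)\asymp\log u$. So Proposition 6 gives a point $u_1$ with
$$|u_1-u|\le\frac{C\log u}{\sqrt u},\qquad g(u_1)\ge e^{-J(u_1)-C_1\log^2u}.$$

Put $d=C_2u^{-1}\log^2u$. For $C_2$ large enough, (18) gives
$$g(u_1+d)\le e^{-J(u_1+d)}\le\tfrac12g(u_1).$$
For $u_0$ large we have $d\le1$. Hence some $u_2\in[u_1,u_1+d]$ satisfies
$$\rho(u_2)\ge\tfrac12g(u_1)\ge e^{-J(u_2)-C\log^2u}.$$

Let $w=u_2-u$. Then $uw^2\le C\log^2u$ and $|w|\le1$. Apply (19) at the point $u_2$, with this $w$ and $\Lambda=3u$. Its error term satisfies
$$\eta\le Ce^{-J(2u)/2}\le Ce^{-\frac32J(u+2)}.$$
By (18), this is negligible compared with $e^{-J(u+2)-C\log^2u}$. Using (22) at $u_2+w$, we obtain
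$$\rho(u)+\eta\ge\exp\big(-2J(u_2)+J(u_2+w)-C\log^2u\big)\ge\exp\big(-J(u)-C\log^2u\big).$$
The last step uses convexity of $J$ and $u=u_2-w$. Absorbing $\eta$ gives the lower bound.

**Lower bound for $0\le u\le u_0$.** By Theorem 1(a), there is a point $u_2$ with $|u_2|\le C$ and $\rho(u_2)\ge c$. Apply (19) at $u_2$ with $w=u_2-u$, which is bounded. Since $\rho\le C$, for all large $\Lambda$ we get
$$\rho(u)\ge ce^{-C\Lambda}-Ce^{-c\Lambda^2}.$$
A large universal choice of $\Lambda$ gives $\rho(u)\ge c$. ∎

### Proof of Theorem 1(c)

By (1),
$$\sigma^{-1}\big[\operatorname{Var}h(t,x)-|x|\big]=2\int_u^\infty(z-u)\rho(z)\,dz=2\int_u^\infty g(z)\,dz .$$

Convexity and $J(0)=0$ give $J(z)\ge J(u)+J(z-u)$ for $z\ge u$. So the last integral is at most $Ce^{-J(u)}$.

For the lower bound, restrict the first integral to $u\le z\le u+(1+u)^{-2}$. On this interval $J(z)\le J(u)+C$, and part (b) applies. ∎

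## 8. Proof of Theorem 2

**Convergence of the variance.** Put $r=t^{-1/3}\le1$, and for $a\ge0$ let
$$Y_a=r\log(L_{-ar}+R_{ar}).$$
Thus $Y_0=t^{-1/3}(h(t,0)+t/24)$. By (4),
$$ER_{ar}^r\le E(L_{(a+1)r}+R_{ar})^r\le e^{((a+1)^3-a^3)/6},$$
and the same bound holds for $L_{-ar}$. Hence $Ee^{Y_0}+Ee^{Y_2}\le C$. Also by (4), $Ee^{-2Y_1}\le1$.

By Hölder's inequality, $a\mapsto Y_a$ is convex. So $Y_0\ge2Y_1-Y_2$, and Cauchy–Schwarz gives $Ee^{-Y_0/2}\le C$. Thus $Y_0$ has exponential tails, uniformly in $t\ge1$.

Since $h(t,x)-h(t,0)$ is $N(0,|x|)$, the variables in (F4) have uniformly bounded fourth moments. Their variances therefore converge. By (1), this says that
$$2\int|z-y|f_t(z)\,dz\longrightarrow g_{\rm BR}(y)\qquad\text{for every }y\in\mathbb R.\tag{23}$$

**Part (a).** We have $f_t(y)=2^{1/3}\rho(2^{1/3}y)$. By Lemma 7 and Montel's theorem, every sequence $t\to\infty$ has a subsequence along which $f_t$ converges locally uniformly on $\mathbb C$ to an entire function $f$.

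Theorem 1(b) and (18) give $f_t(y)\le Ce^{-cy^2}$ on $\mathbb R$. So (23) yields
$$2\int|z-y|f(z)\,dz=g_{\rm BR}(y).$$
Differentiating twice gives $f=g_{\rm BR}''/4=f_{\rm KPZ}$. The limit does not depend on the subsequence, which proves (a).

**Part (b).** Fix $y$ and let $x=(2t^2)^{1/3}y$. For all large $t$ we have $|x|/t\le3/2$, so
$$tI(x/t)=\tfrac8{27}|y|^3 .$$
Let $t\to\infty$ in Theorem 1(b) and use (a).

**Part (c).** This follows from (a), the bound $f_t(y)\le Ce^{-cy^2}$, and dominated convergence. ∎
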